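# A Constant-Factor Approximation for the General Scheduling Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the general scheduling problem, jobs with release times are scheduled preemptively on one machine, and each job pays an arbitrary nondecreasing function of its completion time. The best known polynomial-time approximation ratio was the $O(\log\log P)$ of Bansal and Pruhs, where $P$ is the ratio of the largest to the smallest processing time. We give a randomized polynomial-time $O(1)$-approximation, with no restriction on $P$. This is new even for weighted tardiness. The proof also shows that the knapsack-cover relaxation has constant integrality gap.

## 1. Introduction

An instance of the general scheduling problem (GSP) has $n$ jobs. Job $j$ has an integer release time $r_j\ge0$, an integer size $p_j\ge1$, and a nondecreasing cost function $f_j$ with values in $\mathbb Z_{\ge0}\cup\{\infty\}$. We seek a preemptive single-machine schedule minimizing $\sum_j f_j(C_j)$, where $C_j$ is the completion time of $j$.

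Let $H=\max_j r_j+\sum_jp_j$. The $f_j$ are given by value oracles, and their finite values on $[0,H]$ are at most $2^L$. We assume that a schedule of finite cost exists.

**Previous results.**

- Bansal and Pruhs [BP14] introduced GSP and gave a polynomial-time $O(\log\log P)$-approximation.
- Armbruster, Rohwedder and Wiese [ARW25] gave a $(2+\varepsilon)$-approximation for GSP and a $(1+\varepsilon)$-approximation for weighted tardiness. Their running time is quasi-polynomial, provided that the sizes are quasi-polynomially bounded. They list a polynomial-time constant factor for GSP as open.
- Polynomial-time constant factors were known in special cases. Without release times the ratio is $4+\varepsilon$ [CMSV17]. For weighted flow time, Batra, Garg and Kumar [BGK18] obtained a constant in pseudo-polynomial time. This was made polynomial in [FKL19] and improved to a PTAS in [ARW23].

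**Theorem 1.** There are an absolute constant $C$ and a randomized algorithm for GSP that runs in time polynomial in $n$, $L$ and $\log H$ and returns a schedule of expected cost at most $C\cdot\mathrm{OPT}$. The knapsack-cover relaxation in Section 3 has integrality gap at most $C$.

Theorem 1 includes weighted tardiness with release times, and weighted flow time mixed with hard deadlines. Both are singled out in [ARW25] as beyond the earlier methods for special cases. The constant $C$ is large, and we do not optimize it.

**Approach.** We adapt two ideas of [BGK18]. The first is to reorganize the covering constraints along a laminar family. The second is to smooth the cost of a solution over a binary tree, with geometrically decaying weights, so that every node gets a budget and the total grows only by a constant factor.

Their laminar family relies on the form of the flow-time objective. We instead derive both the family and the budgets from an LP solution, and we replace their dynamic program by a primal-dual algorithm.

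The covering problem in [BP14] has arbitrary demands, and its shallow-cell complexity is too large to give a constant. Scheduling demands are supermodular, so crossing constraints can be uncrossed. We use this to split the problem into a constant number of systems of linear shallow-cell complexity and one remaining system that is closed under unions of crossing intervals.

Section 3 is a standard reduction. Sections 4 and 5 build the budgets and solve covering problems with this closure property. Sections 6–8 carry out the splitting.

## 2. A rounding tool

Call a set system *sparse* if, for every subfamily of $m$ sets and every $k\ge1$, the elements lying in between $1$ and $k$ of these sets have $O(mk^3)$ distinct membership patterns. The hidden constant is absolute.

The next result is the quasi-uniform sampling theorem of Varadarajan [Var10] and Chan, Grant, Könemann and Sharpe [CGKS12], in the multi-cover form of Bansal and Pruhs [BP16].

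**Theorem 2.** Consider a sparse system with nonnegative set costs $c_S$ and integer covering requirements on the elements. Given a fractional multi-cover $x$ with entries in $[0,1]$, a randomized polynomial-time algorithm finds a multi-cover by distinct sets of expected cost $O(\sum_S c_Sx_S)$.

Given nonnegative *masses* $x_S$, we can apply Theorem 2 to $\min\{1,64x_S\}$. At expected cost $O(\sum c_Sx_S)$, this covers every element whose sets have total mass at least $1/64$. We call this *rounding the system*.

A *three-threshold system* is one in which membership is a conjunction of three inequalities, each comparing a parameter of the element with a parameter of the set. Its sets are orthants in $\mathbb R^3$. Orthants have linear union complexity [BSTY98], so these systems are sparse by the Clarkson–Shor bound [CS89]. Disjoint unions of sparse systems are sparse.

## 3. Reduction to large jobs

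This section follows [BP14, CGK10].

For each job $j$ and each $v\in\{0,1,2,4,\dots,2^L\}$, take the latest integer time in $[r_j+p_j,H]$ at which $f_j\le v$, if there is one. These are the *candidates* of $j$. Rounding completion times up to candidates at most doubles the cost. The candidates up to a candidate $b$ have total cost at most $4f_j(b)$, and only the first candidate can have cost zero.

Let $\theta_1<\dots<\theta_T$ be all release times and candidates. From now on, times are denoted by their indices in $\{1,\dots,T\}$. For deadlines $d_j>r_j$ and $s\le t$, put
$$D^d(s,t)=\sum_{j:\ r_j\ge s,\ d_j\le t}p_j-(\theta_t-\theta_s).$$
Earliest-deadline-first meets all the deadlines if and only if $D^d\le0$ everywhere [Hor74].

The relaxation has variables $\xi_{jb}\ge0$ for the candidates $b$ of $j$, with $\sum_b\xi_{jb}=1$. It minimizes $\sum f_j(b)\xi_{jb}$. Write $Y_j(t)=\sum_{b>t}\xi_{jb}$. For every $s<t$ and every $J\subseteq\{j:s\le r_j<t\}$ with $R=p(J)-(\theta_t-\theta_s)>0$, it has the knapsack-cover inequality [CFLP00]
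$$\sum_{j\in J}\min\{p_j,R\}\,Y_j(t)\ge R.\tag{1}$$
Every feasible choice of candidates satisfies (1).

Given $\xi$, let $a_j$ be the first candidate with $Y_j(a_j)<1/84$. We use (1) only for the sets $J(s,t)=\{j:r_j\ge s,\ a_j\le t\}$, for which $R=D^a(s,t)$. Run the ellipsoid method with cost bounds $0,1,2,4,\dots$, testing only these inequalities at each iterate. This finds a vector $\xi$ that satisfies them and has cost $Z\le4\,\mathrm{OPT}$.

Since $\sum_{b\ge a_j}\xi_{jb}\ge1/84$, we have $\sum_j f_j(a_j)\le84Z$.

Call a pair $(s,t)$ with $R=D^a(s,t)>0$ *heavy* if the jobs of $J(s,t)$ with $p_j\ge10R$ have $\sum Y_j(t)\ge1/2$, and *light* otherwise. For a light pair, (1) gives
$$\sum_{j\in J(s,t):\ p_j<10R}p_jY_j(t)\ge R/2.$$

For consecutive candidates $b'<b$ of $j$ with $b'\ge a_j$, form the set $\{(s,t):s\le r_j,\ b'\le t<b\}$. Give it cost $f_j(b)$ and mass $84Y_j(b')<1$. The total fractional cost is at most $4\cdot84Z$.

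For each $k$, the sets of the jobs with $2^k\le p_j<2^{k+1}$ form a three-threshold system. Let $m_k(s,t)$ be its mass on $(s,t)$, and apply Theorem 2 with requirements $\lfloor m_k(s,t)\rfloor$. Let $d_j$ be the largest of $a_j$ and the values $b$ of the chosen sets of $j$. The expected value of $\sum_j f_j(d_j)$ is $O(Z)$.

The sets of one job are disjoint. Hence, for a light pair,
$$D^a(s,t)-D^d(s,t)\ \ge\sum_{k:\,2^k<10R}2^k\bigl(m_k(s,t)-1\bigr)\ \ge\ 21R-20R=R.$$
So $D^d$ is positive only on heavy pairs. From now on $d$ is fixed and $D=D^d$.

An *option* is a pair $o=(j,b)$, where $b>d_j$ is a candidate of $j$. It has cost $c_o=f_j(b)>0$, mass $x_o=2\xi_{jb}\le1$, and *level* $z_o=p_j/10$. We write $r_o,d_o,p_o$ for the parameters of its job, and $b_o=b$. The option *lies in* $(s,t)$ if $r_o\ge s$ and $d_o\le t<b_o$. Put $\Lambda=\sum_oc_ox_o\le2Z$.

Suppose $D(s,t)>0$. Then $(s,t)$ is heavy, $D(s,t)\le R$, and every job of $J(s,t)$ with $p_j\ge10R$ still has $d_j\le t$. Therefore:

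> **(H)** If $D(s,t)>0$, the options that lie in $(s,t)$ and have level at least $D(s,t)$ have total mass at least $1$.

**Proposition 3.** Under (H), one can find in randomized polynomial time a set of options of expected cost $O(\Lambda)$ with the following property. For all $s<t$, the jobs having a chosen option that lies in $(s,t)$ have total size at least $D(s,t)$.

Postponing each job to its latest chosen option then gives feasible deadlines of expected cost $O(Z)$. This rounding applies to every feasible $\xi$, so Proposition 3 implies both parts of Theorem 1. The rest of the paper proves Proposition 3.

## 4. A tree of smoothed budgets

We build a binary search tree on $\{1,\dots,T\}$. Each node $u$ has an open real interval $I_u$ with integer endpoints, an integer *cut* $\tau_u\in I_u$, and a *budget* $g(u)$. The root has interval $(0,T+1)$. The children of $u$ are those components of $I_u\setminus\{\tau_u\}$ that contain an integer.

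If the options with $d_o\in I_u$ have mass at most $1/16$, set $g(u)=0$ and choose $\tau_u$ arbitrarily. Otherwise put
$$\varphi_u(\gamma)=\sum_{o:\ d_o\in I_u}x_o\min\{1,c_o^2/\gamma^2\}.$$
Let $g(u)$ be the least integer power of $4/3$ with $\varphi_u(g(u))\le1/16$. Let $\tau_u$ be a median of the values $d_o\in I_u$, weighted by their terms in $\varphi_u(g(u))$.

**Lemma 4.**

(a) The options with $d_o\in I_u$ and $c_o>g(u)$ have mass at most $1/16$.

(b) If $v$ is a child of $u$, then $g(v)\le\frac34g(u)$.

(c) $\sum_ug(u)=O(\Lambda)$.

*Proof.* Part (a) is immediate, and so is (b) when $g(u)=0$. Otherwise $\varphi_v(g(u))\le1/32$, so $\varphi_v(\frac34g(u))\le\frac{16}9\cdot\frac1{32}<\frac1{16}$. This gives (b).

If $g(u)>0$, minimality gives $\varphi_u(g(u))\ge9/256$. Hence
$$\frac9{256}\sum_ug(u)\le\sum_ox_o\sum_{u:\ d_o\in I_u,\ g(u)>0}\min\{g(u),\,c_o^2/g(u)\}.$$
The inner sum runs along a path. By (b) it is bounded by two geometric series, each of sum at most $4c_o$. ∎

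Let $E\subset(0,T+1)$ be a closed interval containing an integer. There is a unique node $u$ with $\tau_u\in E\subset I_u$. We call it $\operatorname{node}(E)$ and write $g(E)=g(u)$. Enlarging $E$ can only move its node toward the root.

## 5. Covering a family closed under crossing unions

Write intervals as $E=[E^-,E^+]$. A family $\mathcal Q$ is *crossing-closed* if
$$E_1,E_2\in\mathcal Q\ \text{ and }\ E_1^-<E_2^-<E_1^+<E_2^+\quad\Longrightarrow\quad[E_1^-,E_2^+]\in\mathcal Q.$$

A *rectangle* $f$ is a triple $\lambda_f<\pi_f<\mu_f$, together with a cost $c_f>0$ and a mass $x_f$. It *encloses* $E$ if
$$\lambda_f<E^-<\pi_f<E^+<\mu_f.$$
An enclosing rectangle *serves* $E$ if $c_f\le g(E)$, and *covers* $E$ if $c_f\le32g(E)$.

In this section all coordinates are nonintegers in $(0,T+1)$, every interval of $\mathcal Q$ contains an integer, and no $\pi_f$ is an endpoint of an interval of $\mathcal Q$.

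**Theorem 5.** Let $\mathcal Q$ be finite and crossing-closed, and suppose that each of its intervals is served by rectangles of total mass at least $1/16$. In randomized polynomial time one can cover $\mathcal Q$ by rectangles of expected cost $O(\sum_fc_fx_f+\sum_ug(u))$.

*Proof.* **Special nodes.** Call $\operatorname{node}[\lambda_f,\pi_f]$ and $\operatorname{node}[\pi_f,\mu_f]$ *special* for $f$, when they are defined.

Consider the intervals with a fixed node $u$. If $\tau_u<\pi_f$, the condition $E^-<\pi_f$ is automatic. If $\tau_u>\pi_f$, the condition $\pi_f<E^+$ is automatic. So service at special nodes splits into two systems, each a disjoint union of three-threshold systems. Each rectangle appears at most twice in total.

Round both systems, and let $F_0$ be the set of chosen rectangles. Every interval not covered by $F_0$ is served with mass at least $1/32$ by rectangles for which its node is not special.

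**Copies.** Give each rectangle $f$ a right copy and a left copy, both of cost $c_f$.

- The right copy is *active* at $u$ if $\lambda_f<\inf I_u$ and $\tau_u<\pi_f<\sup I_u$. At such a node it *encloses* the intervals $E$ whose right end lies in its *window* $(\pi_f,\mu_f)$.
- The left copy is *active* at $u$ if $\mu_f>\sup I_u$ and $\inf I_u<\pi_f<\tau_u$. At such a node it *encloses* the intervals $E$ with $E^-\in(\lambda_f,\pi_f)$.

A copy encloses nothing else. It serves or covers an enclosed interval under the same cost conditions as before. Whatever a copy covers, its rectangle also covers.

Suppose $f$ serves $E$ at a nonspecial node $u$. If $\tau_u<\pi_f$, then $[\lambda_f,\pi_f]$ contains $\tau_u$ but is not contained in $I_u$, so the right copy serves $E$. Otherwise the left copy serves $E$.

**Algorithm.** We use the primal-dual method with reverse deletion, as in [GW95]. Process the nodes bottom-up. While the current node has an interval $E$ covered neither by $F_0$ nor by a selected copy, raise a variable $\eta_E$ from zero. Stop when some copy serving $E$ has cost equal to the sum of $\eta$ over the intervals it serves, and select that copy.

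At the end, examine the selected copies in reverse order and delete each one that is not needed for covering. Let $F$ consist of $F_0$ and the remaining copies. No copy is overpaid, so
$$\tfrac1{32}\sum_E\eta_E\le2\sum_fc_fx_f.\tag{2}$$

Each copy $f\in F$ has a *private* interval, covered by no other member of $F$. Its private intervals all contain $\pi_f$, so their nodes lie on one path. Choose a private interval $E_f$ whose node $a(f)$ is highest.

Suppose $f\in F$ serves $E$ and $\eta_E>0$. Then $f$ was selected after all intervals at proper descendants of $\operatorname{node}(E)$ were covered. By the order of deletion, $f$ has a private interval that no earlier copy covers. Therefore
$$a(f)\text{ is }\operatorname{node}(E)\text{ or an ancestor of it.}\tag{3}$$

We now analyze the right copies. The left copies are symmetric, since reflection preserves the hypotheses.

Call a right copy $f\in F$ *excess* if it serves some $E$ with $\eta_E>0$ that is also served by a right copy $h\in F$ with $a(h)$ a proper ancestor of $a(f)$. By (3), an excess copy satisfies $c_f\le g(a(f))$.

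**Nonexcess copies.** Fix $E$ with $\eta_E>0$. By (3), the nonexcess right copies in $F$ that serve $E$ have the same node $a(f)$. Their windows all contain $E^+$. Among three such windows, one lies in the union of the other two, and then its interval $E_f$ is not private. So there are at most two such copies. The nonexcess copies of both kinds therefore cost at most $4\sum_E\eta_E$.

**Excess copies.** Fix a node $a$. Call $q\in F$ a *defect at $a$* if $\pi_q\in I_a$ and $c_q>32g(a)$. Let $k_a$ be the number of defects at $a$. We claim that at most $1+2k_a$ excess right copies have $a(f)=a$.

List these copies as $f_1,\dots,f_m$, in increasing order of $t_i=E_{f_i}^+$, and put $t_0=-\infty$ and $t_{m+1}=\infty$. By privacy, the window of $f_i$ lies in $(t_{i-1},t_{i+1})$.

Fix $i<m$, and let $E$ and $h$ witness that $f_i$ is excess. Both $\pi_h$ and $\pi_{f_i}$ lie in the right part of $I_{\operatorname{node}(E)}$, and $f_i$ is active at $a$. By (3), $\tau_a<\pi_h<\sup I_a$. Also $\lambda_h<\inf I_{a(h)}\le\inf I_a$ and $c_h\le g(a)$.

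Thus $h$ is active at $a$ and cheap enough to cover intervals there, so its window contains none of the points $t_k$. Its window meets that of $f_i$, and hence also lies in $(t_{i-1},t_{i+1})$. We obtain
$$E_h^-<\tau_{a(h)}\le\inf I_a<E_{f_{i+1}}^-<\tau_a<E_h^+<t_{i+1}.$$
So $U=[E_h^-,t_{i+1}]$ belongs to $\mathcal Q$, and its node is $a(h)$. By the choice of $E_{f_{i+1}}$, the interval $U$ is not private to $f_{i+1}$. Let $q\in F\setminus\{f_{i+1}\}$ cover $U$.

The window of $h$ misses $t_{i+1}$. So $q\ne h$, and $q$ does not cover $E_h$. The intervals $U$ and $E_h$ have the same node and the same left end. It follows that $q$ is a right copy or a member of $F_0$, and that $E_h^+<\pi_q<t_{i+1}$.

Then $q$ encloses $E_{f_{i+1}}$. It does not cover this private interval, so it is a defect at $a$. Since $\pi_q\in(t_{i-1},t_{i+1})$, each defect arises for at most two indices $i$. This proves the claim.

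By Lemma 4(b), the nodes at which a given $q$ is a defect have total budget at most $4c_q/32$. The excess copies of both kinds therefore cost at most
$$2\sum_ag(a)(1+2k_a)\le2\sum_ag(a)+\tfrac12c(F).$$
Hence $c(F)\le2c(F_0)+8\sum_E\eta_E+4\sum_ag(a)$. Together with (2), this proves the theorem. ∎

## 6. The structure of the demands

### 6.1 Critical pairs

We call the first coordinate of a pair $(s,t)$ its *position*. Note that $D(t,t)=0$. For $s\le q\le t$, let
$$\Delta_t(s,q)=D(s,t)-D(q,t)=\sum_{j:\ s\le r_j<q,\ d_j\le t}p_j-(\theta_q-\theta_s).$$
This quantity is nondecreasing in $t$. Put $M(s,t)=\max_{s\le q\le t}D(q,t)$. For $s<t$, define the *weight*
$$w(s,t)=M(s,t)-M(s+1,t)=\max\Bigl\{0,\ \min_{s<q\le t}\Delta_t(s,q)\Bigr\}.$$
Let $W_t(J)=\sum_{s\in J}w(s,t)$, so that $W_t[s,s')=M(s,t)-M(s',t)$. The pair $(s,t)$ is *critical* if $w(s,t)>0$. In that case $M(s,t)=D(s,t)>0$.

We will use the bound
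$$W_t[s,s')\le M(s,t')-D(q,t')\qquad\text{for }s\le s'\le q\le t\le t'.\tag{4}$$
To see it, note that the right side is nonnegative. If the left side is positive, then $M(s,t)=D(i,t)$ for some $i\in[s,s')$. The left side is then at most $\Delta_t(i,q)\le\Delta_{t'}(i,q)$, which is at most the right side.

**Lemma 6.** Let $s<y\le t\le t'$, and let $(y,t')$ be critical.

(a) $w(s,t')\ge w(s,t)$.

(b) If $(s,t)$ is critical and job $j$ satisfies $s\le r_j<y$ and $t<d_j\le t'$, then $W_{t'}[s,r_j]>p_j$.

*Proof.* (a) For $q>y$ we have $\Delta_{t'}(s,q)>\Delta_{t'}(s,y)$. So the minimum defining $w(s,t')$ is attained at some $q\le y$, and there $\Delta_{t'}(s,q)\ge\Delta_t(s,q)$.

(b) Let $q\le y$ be the first position after $r_j$ with $(q,t')$ critical. By (a), $(s,t')$ is critical. Hence $W_{t'}[s,r_j]=\Delta_{t'}(s,q)\ge\Delta_t(s,q)+p_j>p_j$. ∎

Fix a total order $\prec$ on the options by nonincreasing level. For a critical pair $X$, list the options lying in $X$ in this order. Let $N(X)$ be the shortest prefix of mass at least $1/2$. Let $\operatorname{last}(X)$ be its last option, and let $\kappa(X)$ be the level of that option.

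By (H), this prefix exists and $\kappa(X)\ge D(X)$. The options lying in $X$ with level above $\kappa(X)$ have mass less than $1/2$.

**Lemma 7 (crossing).** Let $X=(s,t)$ and $X'=(y,t')$ be critical, with $s<y\le t\le t'$. Then $(s,t')$ is critical and $D(s,t')\le\max\{\kappa(X),\kappa(X')\}$.

*Proof.* Criticality follows from Lemma 6(a). Let $o$ lie in $(s,t')$ and have $z_o\ge D(s,t')$. If $r_o\ge y$, then $o$ lies in $X'$. If $r_o<y$, then $d_o\le t$, because otherwise Lemma 6(b) gives $D(s,t')>p_o$. In that case $o$ lies in $X$.

If the inequality failed, these options would have mass less than $1/2+1/2$, contradicting (H). ∎

**Lemma 8 (common time).** Let $\mathcal B$ be a family of critical pairs $(s,t)$ that all satisfy $s<\tau\le t$. The options can be split into two classes such that, on each class, the relation $o\in N(X)$ for $X\in\mathcal B$ is a three-threshold system.

*Proof.* For $X=(s,t)$, the relation $o\in N(X)$ means
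$$s\le r_o,\qquad d_o\le t,\qquad t<b_o,\qquad o\preceq\operatorname{last}(X).$$
Put $o$ in the first class if $r_o\ge\tau$, or if some $X_0=(s_0,t_0)\in\mathcal B$ has $s_0\le r_o$, $t_0<d_o$ and $o\preceq\operatorname{last}(X_0)$. For all remaining options, the condition $d_o\le t$ follows from the other three.

For the first class, the condition $s\le r_o$ follows from the other three. This is clear if $r_o\ge\tau$. Otherwise, a violation would give $s_0\le r_o<s\le t_0<d_o\le t$. Lemma 6(b) would then give $D(s_0,t)>p_o$, while Lemma 7 gives $D(s_0,t)\le z_o$. ∎

### 6.2 Zones

Call an integer interval $[h,t]$ *mergeable* if every critical pair $(y,t')$ with $h\le y\le t<t'$ satisfies $\kappa(y,t')\ge M(h,t')$. The singleton $[t,t]$ is always mergeable.

For each time $t$ we define a partition of the positions $1,\dots,t-1$ into intervals called *zones*. Listed from left to right, they form the *stack at time $t$*. The stack at time $1$ is empty.

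To pass from time $t$ to time $t+1$, consider $t$ and the left ends of the current zones. Let $h$ be the smallest of these for which $[h,t]$ is mergeable. Remove the zones contained in $[h,t]$ and append the zone $[h,t]$.

We name a zone by its right end $\beta$ and denote its left end by $\underline\beta$. Its *life* is the set $\{\beta+1,\dots,e(\beta)\}$ of times at which it is in the stack. The part of the stack before $\beta$ does not change during this life. So if $\beta'<\beta$ are ever in the stack together, the life of $\beta'$ contains that of $\beta$. The lives thus form a laminar family.

**Lemma 9 (survival).** Let $X=(s,t)$ be critical, and let $\beta$ be in the stack at time $t$, with $s<\underline\beta$. Then some $q\in[\underline\beta,\beta+1]$ has $D(q,t)>-\kappa(X)$.

*Proof.* Suppose not. Take the largest $k\le t$ such that $D(q,t)\le-\kappa(X)$ for all $q\in[\underline\beta,k]$. Since $D(t,t)=0$, we have $\beta<k<t$. We show that $[\underline\beta,k]$ is mergeable. This removes $\beta$ from the stack by time $k+1\le t$, which is a contradiction.

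Let $(y,t')$ be critical, with $\underline\beta\le y\le k<t'$. If $t'\le t$, then $\Delta_t(y,k+1)\ge\Delta_{t'}(y,k+1)>0$. This gives $D(k+1,t)<-\kappa(X)$, contrary to the choice of $k$.

So $t'>t$, and
$$D(s,t')>\Delta_{t'}(s,y)\ge\Delta_t(s,y)>\kappa(X).$$
Lemma 7 now gives $\kappa(y,t')\ge D(s,t')=M(s,t')\ge M(\underline\beta,t')$. ∎

### 6.3 Cells

A *cell* is a pair $X=(\rho,t)$, where $\rho$ is a zone in the stack at time $t$ and the weight $\delta(X)=W_t[\underline\rho,\rho]$ is positive. Let $y_X$ be the last position of $\rho$ with $(y_X,t)$ critical. We write $N(X)$ and $\kappa(X)$ for $N(y_X,t)$ and $\kappa(y_X,t)$. Since zones are mergeable,
$$\kappa(X)\ge M(\underline\rho,t)\ge\delta(X).\tag{5}$$

An option $o$ is *internal* to $X$ if $y_X\le r_o\le\rho$, $d_o\le t<b_o$ and $z_o\ge\delta(X)$. By (5), every $o\in N(X)$ with $r_o\le\rho$ is internal to $X$.

**Lemma 10.** The system in which each option covers the cells to which it is internal is sparse.

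*Proof.* Fix $m$ options and $k\ge1$. Process the cells in order of time. Keep the options with $d_o\le t<b_o$ at *virtual positions*, which are initially their release times and are used in their place.

When processing $X=(\rho,t)$, we may move an option with $z_o<\delta(X)$ between any two positions of $[y_X,\rho]$. This does not change whether it is internal to $X$ or to a later cell $X'=(\rho',t')$. Indeed, the zone $\rho'$ either contains $\rho$ or is disjoint from it. So $[y_{X'},\rho']$ contains or avoids $[y_X,\rho]$, unless $y_X<y_{X'}\le\rho$. In that last case Lemma 6(a) gives $\delta(X')\ge\delta(X)>z_o$.

Suppose at most $k$ of our options are internal to $X$. As long as $[y_X,\rho]$ has at least $k+2$ occupied positions, two of them hold only options of level below $\delta(X)$. Merge these two positions.

When this stops, the options internal to $X$ are a $\prec$-prefix, of length at most $k$, of the options in a run of at most $k+1$ consecutive occupied positions.

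The whole process has at most $m$ insertions, $m$ deletions and $m$ merges. Each of these events creates or alters $O(k^2)$ such runs, and each run has at most $k$ relevant prefixes. Hence there are $O(mk^3)$ patterns. ∎

An option $o$ *settles* the cell $X=(\rho,t)$ if it lies in $(y_X,t)$ and $W_t[\underline\rho,r_o]\le z_o$. Internal options settle $X$. By (5), so do all options in $N(X)$.

**Lemma 11.** Let $X_1=(\rho_1,t_1)$ and $X_2=(\rho_2,t_2)$ be cells with $\rho_1<\rho_2$ and $t_1<t_2$, where both zones are in the stack at both times. Then $U=(\rho_1,t_2)$ is a cell, and every option settling $U$ settles $X_1$ or $X_2$.

*Proof.* We have $y_{X_1}<y_{X_2}<t_1$. By Lemma 6(a), $U$ is a cell and $y_U\ge y_{X_1}$. Let $o$ settle $U$. If $r_o\ge y_{X_2}$, then $o$ settles $X_2$.

Otherwise $y_{X_1}\le r_o<y_{X_2}$. Lemma 6(b) forces $d_o\le t_1$, and Lemma 6(a) gives $W_{t_1}[\underline\rho_1,r_o]\le W_{t_2}[\underline\rho_1,r_o]\le z_o$. So $o$ settles $X_1$. ∎

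## 7. Chains and periods

### 7.1 Chains and guards

For a zone $\beta$, let $u(\beta)=\operatorname{node}[\beta+1,e(\beta)]$. The zones with $u(\beta)=u$ form *chain $u$*. They are all in the stack at time $\tau_u$. They are consecutive there, because an interval nested between two intervals with node $u$ also has node $u$. The first zone of a chain is its *head*.

A zone $\beta$ in the stack at time $t$ is *visible* if it is a head or if $t<\tau_{u(\beta)}$. The *guard* of $\rho$ at time $t$ is the first visible zone after $\rho$ in the stack, if there is one.

If the guard is $\sigma$, put
$$\ell(\rho,t)=\sigma+\tfrac12+\tfrac{\rho}{4T}.$$
For fixed $t$, this is strictly increasing in $\rho$. A cell $X=(\rho,t)$ with guard $\sigma$ is represented by the interval
$$E(X)=[\ell(\rho,t),\ t+\tfrac14].$$
The integers in $E(X)$ are $\sigma+1,\dots,t$.

**Lemma 12.** Let $\sigma$ be visible at time $t'$. For all $t$ with $\sigma<t\le t'$, the zones up to $\sigma$ in the stack and their visibility are the same. In particular, $\ell(\rho,t)$ is constant over these times for every zone $\rho$ before $\sigma$.

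*Proof.* Only visibility needs proof. Let $\rho\le\sigma$ be a nonhead zone of chain $u$ in the stack. If $\sigma$ is in chain $u$, then it is not the head, so $t\le t'<\tau_u$. Otherwise the life of $\sigma$ lies in $I_u$ and does not contain $\tau_u$, so $t$ and $t'$ are on the same side of $\tau_u$. ∎

### 7.2 Periods of an option

The *support zones* of an option $o$ are the zones $\beta$ in the stack at time $d_o$ that have $\underline\beta\le r_o$. They depend only on the job. At every time $t\ge d_o$, the surviving support zones form an initial segment of the stack.

A support zone $\beta$ is *affordable* if $c_o\le32g(u(\beta))$. The affordable support zones form an initial segment of the support zones.

Suppose that $d_o\le t<b_o$ and that an affordable support zone is in the stack at time $t$. Let $\beta$ be the last such zone, and let $u=u(\beta)$. Give $t$ the label "zone $\beta$" if $t<\tau_u$, and the label "chain $u$" otherwise.

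The times with a given label form an interval, called a *period* of $o$. No zone of chain $u$ leaves the stack before time $\tau_u$, so each chain gives $o$ at most two periods.

The *pivot* of a period is its labelling zone, or the head of its labelling chain. The definitions give:

> **(P)** Throughout a period, the pivot is a visible support zone, and no visible affordable support zone comes after it.

A period is *used* if it contains the time of a cell $X=(\rho,t)$ such that $o\in N(X)$ and $\rho$ is an affordable support zone of $o$. Let $n_o$ be the number of used periods of $o$.

**Lemma 13.** $\sum_on_oc_ox_o=O(\Lambda)$.

*Proof.* For each $o$, set aside two chains: the chain of its last affordable support zone, and the chain of its last period. These account for at most four periods per option, and so contribute at most $4\Lambda$.

Let $u$ be any other chain that gives $o$ a used period. Let $e_u$ be the end of the life of its head. Since $o$ has a later period in another chain, $b_o>e_u$. Let $v$ be the chain following $u$ among the affordable support zones of $o$, and let $\sigma$ be its head. Charge $o$ to $v$. Note that $c_o\le32g(v)$.

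The chain $v$ determines $u$, since $u$ is the chain of the zone just before $\sigma$. Define
$$S_v=\{o':\ \sigma\text{ is a support zone of }o'\text{ and }b_{o'}>e_u\}.$$
Then $o\in S_v$.

Let $X=(\rho,t)$ witness that the period is used. Then $e(\sigma)<t\le e_u$ and $\rho<\underline\sigma$. Every $o'\in S_v$ lies in $(y_X,t)$, because $r_{o'}\ge\underline\sigma$ and $d_{o'}\le e(\sigma)<t<b_{o'}$. Since $o\in N(X)$, the options preceding $o$ in $S_v$ have mass less than $1/2$.

The options charged to $v$ therefore have total mass at most $3/2$. Each charge accounts for at most two periods. So the sum is at most $4\Lambda+96\sum_vg(v)$, which is $O(\Lambda)$ by Lemma 4(c). ∎

## 8. Proof of Proposition 3

### 8.1 One rectangle per period

A cell $X=(\rho,t)$ is *remote* for $o$ if all of the following hold:

- $o\in N(X)$;
- the guard $\sigma$ of $X$ exists and is a support zone of $o$;
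- $c_o\le g(E(X))$.

In this case $\sigma$ is affordable, because the integers of $E(X)$ lie in its life. So $t$ is in a used period of $o$, and by (P) the zone $\rho$ comes before the pivot of that period.

Consider a period of $o$ that contains the time of a remote cell. Use the following notation.

- $\sigma^*$ is the pivot.
- $\alpha$ and $\omega$ are the first and last times of remote cells in the period.
- $\rho_0$, the *base*, is the smallest zone of these cells.
- $A\ge\sigma^*$ is the last support zone, affordable or not, in the stack at time $\alpha$.

If $A$ is followed by a zone $\beta$ in the stack at time $\alpha$, put $\pi=\beta+\frac12$. Otherwise $A=\alpha-1$, and we put $\pi=\alpha-\frac18$. The rectangle of the period is
$$\bigl(\ell(\rho_0,\omega),\ \pi,\ \omega+\tfrac12\bigr),$$
with cost $c_o$ and mass $x_o$.

By Lemma 12, $\ell(\rho_0,t)=\ell(\rho_0,\omega)$ whenever $\sigma^*<t\le\omega$. Every remote cell $(\rho,t)$ of the period has $\ell(\rho,t)<\sigma^*+\frac34<\pi<\alpha$. Hence:

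> **(S)** The rectangle serves $E(X)$ for every remote cell $X$ of the period whose zone is not the base.

### 8.2 The algorithm and its cost

For a zone $\rho$, let $O_\rho$ be the set of options having a used period with label "zone $\rho$" or with base $\rho$. For a chain $u$, let $O_u$ be the set of options having a used period with label "chain $u$". Consider three kinds of incidence.

1. The internal incidences of Lemma 10.
2. For each zone $\rho$, the relation $o\in N(X)$ between $O_\rho$ and the cells $X=(\rho,t)$.
3. For each chain $u$, the relation $o\in N(X)$ between $O_u$ and the cells $X=(\rho,t)$ with $u(\rho)=u$ and $t\ge\tau_u$.

Lemma 8 applies to each relation in item 2 with $\tau=\rho+1$, and to each relation in item 3 with $\tau=\tau_u$. Use separate copies of an option for different zones and chains. Then items 2 and 3 each split into two sparse systems, so there are five sparse systems in total.

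**Step 1.** Round these five systems and choose the resulting options. By Lemma 13, the expected cost is $O(\Lambda)$.

Call a cell *open* if no chosen option settles it. An open cell has mass less than $1/16$ in each of the five systems.

**Lemma 14.** Every open cell $X$ has a guard, and $E(X)$ is served by rectangles of total mass at least $1/16$. The family $\mathcal Q=\{E(X):X\text{ open}\}$ is crossing-closed.

*Proof.* Let $X=(\rho,t)$ be open. We classify each $o\in N(X)$ by the first case that applies.

(i) $r_o\le\rho$. Then $o$ is internal to $X$.

In all other cases $\rho<r_o<d_o\le t$, so $\rho$ is a support zone of $o$ and $d_o\in I_{u(\rho)}$.

(ii) $c_o>g(u(\rho))$. These options have mass at most $1/16$, by Lemma 4(a).

In the remaining cases $\rho$ is affordable, and $t$ is in a used period of $o$.

(iii) $X$ has no guard, or its guard is not a support zone of $o$. Then no surviving support zone after $\rho$ is visible, so all of them belong to the chain of $\rho$. If $t<\tau_{u(\rho)}$, there are no such zones, and $o\in O_\rho$. Otherwise $o\in O_{u(\rho)}$. So the incidence occurs in item 2 or item 3.

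(iv) The guard is a support zone and $c_o>g(E(X))$. Here $d_o\in E(X)$, so these options have mass at most $1/16$.

(v) $X$ is remote for $o$. If $\rho$ is the base of the period, the incidence occurs in item 2. Otherwise a rectangle of $o$ serves $E(X)$, by (S).

The last alternative therefore has mass at least $\frac12-\frac2{16}-\frac5{16}=\frac1{16}$. In particular, $X$ has a guard.

Now let $X_i=(\rho_i,t_i)$ be open cells with $E(X_1)^-<E(X_2)^-<E(X_1)^+<E(X_2)^+$. The guard $\sigma$ of $X_2$ satisfies $\sigma<t_1<t_2$. By Lemma 12,
$$\ell(\rho_2,t_1)=\ell(\rho_2,t_2)>\ell(\rho_1,t_1),$$
so $\rho_1<\rho_2$. By Lemma 12 again, $\rho_1$ is in the stack at time $t_2$ and $\ell(\rho_1,t_2)=\ell(\rho_1,t_1)$. By Lemma 11, $(\rho_1,t_2)$ is an open cell. Its interval is $E(X_1)\cup E(X_2)$. ∎

The conventions of Section 5 hold. The fractional part of each $\pi$ is $\frac12$ or $\frac78$, while interval endpoints have fractional part $\frac14$ or in $(\frac12,\frac34)$.

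**Step 2.** Apply Theorem 5 to $\mathcal Q$, and choose the option of every selected rectangle. By Lemmas 4(c) and 13, the expected cost is $O(\Lambda)$.

The numbers of options, zones, cells and periods are polynomial, and so is the bit length of each budget. Thus both steps run in polynomial time.

### 8.3 Feasibility

A rectangle may cover cells that are not remote for its option. We show that its job is nevertheless large enough for all of them.

Fix a rectangle of an option $o$, with the notation of Section 8.1, and write $z=z_o$. Among the remote cells of the period, take the latest one in zone $\rho_0$, one at time $\alpha$, and one at time $\omega$. Let $y_0,y_\alpha,y_\omega$ be their last critical positions. All three cells have $\kappa\le z$, and all three positions are less than $\underline{\sigma^*}\le r_o$.

**Lemma 15.** Suppose the rectangle covers $E(X)$, where $X=(\rho,t)$. Then $o$ lies in $(y_X,t)$, and one of the following holds.

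(a) $\alpha\le t\le\omega$, the zone $\rho$ is contained in $J=[y_0,\underline{\sigma^*})$, and $W_t(J)\le2z$.

(b) $t<\alpha$, the zone $\rho$ is contained in $[y_0,\underline\beta)$, and $W_t[y_0,\underline\beta)\le4z$. Moreover, $\beta$ is the first nonsupport zone in the stack at time $t$.

*Proof.* Either $y_0=y_\omega$, or $y_0<y_\omega$ and Lemma 7 applies. In both cases $M(y_0,\omega)\le z$. Lemma 9, applied to $(y_\omega,\omega)$ and $\sigma^*$, gives $q\in[\underline{\sigma^*},\sigma^*+1]$ with $D(q,\omega)>-z$. By (4),
$$W_{t'}(J)\le2z\qquad\text{for }\sigma^*<t'\le\omega.\tag{6}$$

Since the rectangle encloses $E(X)$, we have $\sigma^*<\pi<t\le\omega$ and $\ell(\rho,t)>\ell(\rho_0,t)$. So $\rho>\rho_0$.

Let $\sigma$ be the guard of $X$. If $\pi=\beta+\frac12$, then $\sigma<\beta<t$, so $\sigma$ precedes $\beta$ in the stack throughout the life of $\beta$. If $\pi=\alpha-\frac18$, then $\sigma<\alpha\le t$. In both cases $\sigma$ is in the stack at time $\alpha$, and $\sigma\le A$.

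Thus $\sigma$ is a support zone, and $y_X<\underline\sigma\le r_o$. It is affordable, because $c_o\le32g(E(X))\le32g(u(\sigma))$.

Suppose $t\ge\alpha$. Then $t$ is in the period, so $d_o\le t<b_o$. By (P), $\sigma\le\sigma^*$. Now (6) gives (a).

Suppose $t<\alpha$. Then $\beta$ exists and $\beta<t$. By (6),
$$M(y_0,\alpha)\le W_\alpha(J)+M(y_\alpha,\alpha)\le3z.$$
Lemma 9, applied to $(y_\alpha,\alpha)$ and $\beta$, gives $q'\in[\underline\beta,\beta+1]$ with $D(q',\alpha)>-z$. By (4), $W_t[y_0,\underline\beta)\le4z$.

It remains to show that $d_o\le t$. Otherwise $\beta<t<d_o\le\alpha$, so $\beta$ is in the stack at time $d_o$. It is not a support zone, so $y_X\le r_o<\underline\beta\le q'\le t$. Since $(y_X,t)$ is critical,
$$\Delta_\alpha(y_X,q')\ge\Delta_t(y_X,q')+p_o>10z.$$
But $\Delta_\alpha(y_X,q')\le M(y_0,\alpha)-D(q',\alpha)<4z$, a contradiction. Hence $d_o\le t<b_o$.

Finally, the stack up to $\beta$ is the same at times $t$ and $\alpha$. So $\beta$ is the first nonsupport zone at time $t$. ∎

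Assign each cell to one job. If the cell is not open, use the job of an option that settles it in Step 1. If it is open, use the job of a selected rectangle that covers its interval. In both cases, that job has a chosen option lying in $(y_X,t)$.

Fix a job $j$ and a time $t$, and put $z=p_j/10$. We bound the total weight of the cells at time $t$ assigned to $j$.

- **Settled cells.** Their weight lies in intervals $[\underline\rho,r_j]$, each of weight at most $z$. These intervals are nested, so the total is at most $z$.

- **Cells of type (b).** They lie in intervals of weight at most $4z$ whose common right end is determined by $j$ and $t$. The total is at most $4z$.

- **Cells of type (a).** They lie in intervals of weight at most $2z$, one for each rectangle involved. Let $J$ be such an interval with the leftmost left end, and $J'$ one with the rightmost right end. Use primes for the parameters of $J'$. If there is a gap between them, it is contained in $[y_\alpha,y'_{\omega'})$, and
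$$y_\alpha<y'_{\omega'}\le r_j<\alpha\le t\le\omega'.$$
By Lemmas 6(a) and 7, the gap has weight at most $M(y_\alpha,\omega')\le z$ at time $t$. The total is at most $2z+z+2z=5z$.

So at each time, job $j$ is assigned weight at most $10z=p_j$.

Now fix $s<t$. Every critical pair $(s',t)$ with $s'\ge s$ belongs to a cell $X$ with $y_X\ge s$. That cell is assigned to a job having a chosen option that lies in $(s,t)$. The total size of these jobs is therefore at least
$$W_t[s,t)=M(s,t)\ge D(s,t).$$
This proves Proposition 3, and with it Theorem 1. ∎
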